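# $\mathbb C^\times$-fixed-points in a space of twisting sheaves and an exact genus-one mirror formula for Calabi–Yau manifolds in Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bershadsky, Cecotti, Ooguri and Vafa predicted that the genus-one Gromov–Witten potential of a Calabi–Yau manifold is a combination of logarithms of periods, Wronskians and a discriminant. We prove such a formula, in every dimension and for any number of Kähler parameters, for smooth anticanonical divisors in a Fano manifold $Y$ that satisfies the Virasoro constraints. The same formula holds for Calabi–Yau complete intersections of divisors proportional to $-K_Y$. The hypothesis on $Y$ is a theorem when its quantum cohomology is generically semisimple, in particular for Grassmannians and flag manifolds. The discriminant is the characteristic (super)determinant of quantum multiplication by $c_1(Y)$. This extends the theorems of Zinger and Popa beyond projective space and proves the genus-one formula for the Calabi–Yau threefolds in Grassmannians studied by Hosono–Konishi and Haghighat–Klemm.

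## 0. Introduction and outline.

**Introduction.**

In [BCOV], Bershadsky, Cecotti, Ooguri and Vafa predicted the genus-one Gromov–Witten invariants of a Calabi–Yau threefold from the periods of its mirror. Klemm and Pandharipande [K-P] treated fourfolds in the same way. The prediction was proved for hypersurfaces in projective space by Zinger [Zi], and for complete intersections in projective space by Popa [Po]. Kim and Lho [K-L] gave a second proof, based on the wall-crossing of [CF-K]. Lho [Lho] treated hypersurfaces in a product of two projective spaces with one Kähler parameter set to zero. For complete intersections in Grassmannians there are predictions of Hosono–Konishi [Ho-K] and Haghighat–Klemm [Ha-K], of which we know no proof in the literature.

The purpose of this article is to prove one formula for a general Fano ambient manifold. Let $c_1(Y)=nH$, and let $X\subset Y$ be an $N$-dimensional Calabi–Yau complete intersection of multiples of $H$. Under the mirror map, the genus-one potential of $X$ is

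$$
F_1^X=\frac{\chi(X)}{24}\log w_0-\frac12\sum_{p=0}^{N-1}\log w_{\min(p,\,N-1-p)}-\kappa_N\log\Delta,
\qquad
\kappa_N=\begin{cases}\frac{N+1}{48},&N\text{ odd},\\[1mm] \frac{N-2}{48},&N\text{ even}.\end{cases}
\tag{0.1}
$$

Here $w_0$ is the holomorphic period, the $w_p$ are Wronskians of periods, and $\Delta=\operatorname{sdet}(1-H\star)$. All are explicit in the small quantum cohomology of $Y$. Cf. Sec. 1 and Theorem 4.3.1.

We assume that $Y$ satisfies the Virasoro constraints. By Givental and Teleman [Gi], [Te], this holds whenever the quantum cohomology of $Y$ is generically semisimple. That includes Grassmannians and, by [LLYZ], every $G/P$. A proof of the constraints for all smooth projective varieties is presented in [L-W], whose authors state that they have not yet verified it independently. We do not use it. Granting it, (0.1) holds for every Fano manifold.

The first step compares $X$ with the Euler-twisted theory of $Y$. We move a twist by the marked point along a chain of rational components until it reaches the elliptic part of the curve, where it kills $H^1$. The intermediate twisting sheaves form a space with a $\mathbb C^\times$-action, and localization on it gives the comparison. Localization on such a master space is a standard tool in wall-crossing, cf. [Zh]. For projective space, comparisons of this kind come from quasimaps [CF-K], [K-L], [G-Z-Z], and a recursive comparison for general hypersurfaces is in [F-L]. Our argument needs no presentation of $Y$ as a quotient. Cf. Sec. 2.

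The second step is a contiguity relation and a duality for the Wronskians. For hypersurfaces, the contiguity relation is a form of Dubrovin's equations for twisted periods [Du]. Cf. Sec. 3.

The third step sums the Virasoro operators of $Y$ to an operator that shifts the equivariant parameter of the twisted theory. The genus-one part of the resulting constraint integrates to (0.1). That these constraints control the genus-one potential along powers of the Euler field goes back to Dubrovin–Zhang [D-Z] and Liu [Liu]. Cf. Sec. 4.

**Outline.**

1. Background and notations.
2. The $\mathbb C^\times$-fixed-point components and quantum Lefschetz in genus one.
   - 2.1 The space of twisting sheaves.
   - 2.2 The fixed-point components and their contributions.
   - 2.3 The comparison of genus-one potentials.
3. The Wronskians of the hypergeometric series.
   - 3.1 The contiguity relation.
   - 3.2 Duality.
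4. An exact computation of $F_1^X$ from the Virasoro constraints.
   - 4.1 The Virasoro operators as a shift operator.
   - 4.2 The genus-one constraint.
   - 4.3 An exact expression of $F_1^X$.
5. Remarks on the BCOV conjecture.

## 1. Background and notations.

• **The Calabi–Yau manifold.** Let $Y$ be a complex Fano manifold of dimension $m$. Let $\mathcal O(1)$ be an ample line bundle with first Chern class $H$, such that $c_1(Y)=nH$. Fix positive integers with $d_1+\dots+d_r=n$ and $N:=m-r\ge1$. Let
$$Y=Y_0\supset Y_1\supset\dots\supset Y_r=X,$$
where $Y_k$ is a smooth member of $|\mathcal O_{Y_{k-1}}(d_k)|$. The case $n=r=1$ is that of an arbitrary smooth anticanonical divisor.

Curve classes are pushed forward to $H_2(Y,\mathbb Z)$. Put
$$|\beta|=H\cdot\beta,\qquad \partial q^\beta=|\beta|\,q^\beta,\qquad \tilde q^{\,\beta}=\Big(\prod_a d_a^{d_a}\Big)^{|\beta|}q^\beta .$$
The derivation $\partial$ is injective on series without constant term. The sign $\equiv$ means equality up to a term independent of $q$.

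List the fractions $l/d_a$, for $l\ge1$ and $1\le a\le r$, with multiplicity as $\alpha_1\le\alpha_2\le\cdots$. Extend the list to $i\in\mathbb Z$ by $\alpha_{i+n}=\alpha_i+1$. Then
$$\alpha_{1-r-i}=-\alpha_i,\qquad \alpha_i=0\iff 1-r\le i\le0 .$$

• **Gradings.** Let $V=H^*(Y,\mathbb C)$ and $V^j=\bigoplus_l H^{j,l}(Y)$. Let $\mu$ act on $V^j$ by $j-m/2$. All our operators on $V$ preserve parity. Their supertrace $\operatorname{str}$ is the even trace minus the odd trace, and $\operatorname{sdet}$ is the even determinant divided by the odd one. We write $\operatorname{pr}_p$ and $\operatorname{pr}_{\le p}$ for the projections to $V^p$ and $V^{\le p}$, and $\operatorname{str}_p$ for the supertrace of the block $V^p\to V^p$.

An operator depending on $(\lambda,z)$ has *degree* $e$ if its block $V^j\to V^i$ is homogeneous of degree $e+j-i$ in $(\lambda,z)$. Polynomiality in $\lambda$ or $z$ refers to each coefficient of $q^\beta$ separately.

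• **Genus-zero data of $Y$.** Write small quantum multiplication by $H$ as $\sum q^\beta U_\beta$. Then $U_\beta V^j\subset V^{j+1-n|\beta|}$. Put $M_0=1$ and, for $\beta\ne0$,
$$M_\beta(z)v=\operatorname{ev}_{1*}\Big(\frac{\operatorname{ev}_2^*v}{z-\psi_1}\cap[\overline M_{0,2}(Y,\beta)]^{\rm vir}\Big).$$
The operator $M_\beta$ has degree $-n|\beta|$ and maps $V^j$ into $V^{\ge j-n|\beta|}$. It is determined by the quantum differential equation
$$(H+|\beta|z)M_\beta=\sum_{\beta'+\beta''=\beta}M_{\beta'}U_{\beta''}.\tag{1.1}$$

The *discriminant* is
$$\Delta=\operatorname{sdet}(1-U),\qquad U=\sum_\beta\tilde q^{\,\beta}U_\beta .$$
Define $\Psi_p:V\to V^{\le p}$ by
$$\Psi_pv=\sum_\beta\tilde q^{\,\beta}\operatorname{pr}_{\le p}\prod_{i=1}^{p-j+n|\beta|}(H+\alpha_i)\,M_\beta(1)v,\qquad v\in V^j,\tag{1.2}$$
where empty products are $1$. The *$p$-th Wronskian* $w_p$ is $\operatorname{sdet}(\Psi_p|_{V^{\le p}})$ divided by its constant term, which is nonzero. We set $w_p=1$ for $p<0$.

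• **The hypergeometric series and the mirror map.** With parameters $\lambda_1,\dots,\lambda_r$, put
$$\mathbb I=\sum_\beta q^\beta\prod_{a=1}^r\prod_{l=1}^{d_a|\beta|}(d_aH+\lambda_a+lz)\;M_\beta(z),\qquad I=\mathbb I\,1 .$$
Since $\mathbb I$ has degree zero,
$$I=w_0\big(1+\hat\tau/z+O(z^{-2})\big),\qquad \hat\tau=\tau+\sum_a\lambda_a\tau_a .$$
Here $\tau$ is an $H^2(Y)$-valued series and the $\tau_a$ are scalar series. They are independent of the $\lambda_a$ and have no constant term. The mirror map is $Q^\beta=q^\beta e^{\tau\cdot\beta}$. The series to be computed is
$$F_1^X=-\frac1{24}\int_Xc_{N-1}(X)\,\tau+\sum_{\beta\ne0}Q^\beta\deg[\overline M_{1,0}(X,\beta)]^{\rm vir}.$$

• **Twisted invariants.** For a perfect complex $K$, put $e_\lambda(K)=\sum_i\lambda^{\operatorname{rk}K-i}c_i(K)$. Let $\langle\cdots\rangle^{(k)}$ be the invariants of $Y_k$ with the extra factor $\prod_{a>k}e_{\lambda_a}(R\pi_*f^*\mathcal O(d_a))$. On $Y_k$ we always set $\lambda_1=\dots=\lambda_k=0$. Put
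$$J^{(k)}=1+\sum_{\beta\ne0}Q^\beta\operatorname{ev}_{1*}\Big(\frac{\prod_{a>k}e_{\lambda_a}\big(\pi_*(f^*\mathcal O(d_a)(-x_1))\big)}{z-\psi_1}\cap[\overline M_{0,2}(Y_k,\beta)]^{\rm vir}\Big).$$

For $k=0$, let $\langle\!\langle\cdots\rangle\!\rangle_g$ and $*$ be the twisted correlators and quantum product at the point $\hat\tau$, with Novikov variables $q$. For bases $\phi_i,\phi^i$ dual under the twisted pairing, put
$$Sv=v+\sum_i\Big\langle\!\!\Big\langle v,\frac{\phi_i}{z-\psi}\Big\rangle\!\!\Big\rangle_0\phi^i .$$
This operator has degree zero, and it is polynomial in the $\lambda_a$ by convexity. With $\nabla=z\partial+H$, it satisfies
$$\nabla S=S\,\Omega,\qquad \Omega=(H+\partial\hat\tau)*.$$

**Fact 1.1 [quantum Lefschetz in genus zero].** ([C-G: Theorem 2], [CCIT], [Co].)

1. *$J^{(k)}$ is the restriction of $e^{-\hat\tau/z}I/w_0$ to $Y_k$.*
2. *$\mathbb I=SG$, where $G$ is polynomial in $z$, $G=1$ at $q=0$, and $G1=w_0$.*

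Item (2) says that the columns of $\mathbb I$ are tangent to the twisted Lagrangian cone. This holds because they are the first derivatives of the big hypergeometric modification, which lies on the cone. The operator $G$ has degree zero and is polynomial in the $\lambda_a$.

• **Quantization.** We use the formalism of [Gi] with $z$ replaced by $-z$. Thus $v(z)\in V[z]$ stands for the insertion $v(-\psi)$, and $[\ \cdot\ ]_+$ is the projection to $V[z]$. The point of the twisted cone over $\hat\tau$ is $zS1$, and the tangent space there is $SV[z]$.

The *Virasoro constraints* for $Y$ say that the quantizations of
$$\ell_k=z^{-1}(z\ell_0)^{k+1}\quad(k\ge-1),\qquad \ell_0=z\partial_z+\tfrac12+\mu-nH/z,$$
annihilate the total descendant potential of $Y$, after a constant is added for $k=0$.

**Fact 1.2 [quantum Riemann–Roch].** ([C-G: Theorem 1].) *Let $\lambda_a=d_a\lambda$. Define a series $\Gamma(x,\lambda,z)$ in $\lambda^{-1}$ by*
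$$\log\Gamma=\frac nz\Big((x+\lambda)\log\big(1+\tfrac x\lambda\big)-x\Big)+\frac r2\log\big(1+\tfrac x\lambda\big)+\Upsilon\Big(\frac z{x+\lambda}\Big),$$
$$\Upsilon(y)=\sum_{a=1}^r\sum_{l\ge1}\frac{B_{2l}}{2l(2l-1)}\Big(\frac y{d_a}\Big)^{2l-1},$$
*where the $B_{2l}$ are the Bernoulli numbers. The twisted descendant potential of $Y$ is obtained from the untwisted one by the quantization of $\Gamma(H,\lambda,z)^{-1}$, up to a constant factor and constant rescalings of $q$ and $\hbar$.*

The middle term of $\log\Gamma$ accounts for the change of pairing. As for Stirling's series,
$$\Gamma(x+z,\lambda,z)=\lambda^{-n}\prod_{i=1}^n(x+\lambda+\alpha_iz)\cdot\Gamma(x,\lambda,z).\tag{1.3}$$

**Fact 1.3 [genus-one recursion].** *For $u=u_0+u_1z+\cdots$,*
$$\langle\!\langle[Su]_+\rangle\!\rangle_1=\langle\!\langle u_0\rangle\!\rangle_1-\tfrac1{24}\operatorname{str}(u_1*).$$

This is the ancestor–descendant relation ([K-M], [Gi: Sec. 5]), together with the boundary expression for $\psi$ and the relation $\psi^2=0$ on $\overline M_{1,1}$.

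## 2. The $\mathbb C^\times$-fixed-point components and quantum Lefschetz in genus one.

The Virasoro constraints are not used in this section.

### 2.1 The space of twisting sheaves.

Fix $d\ge0$. Let $\mathfrak M$ be the smooth Artin stack of one-pointed prestable genus-one curves $(C,x)$ whose components carry nonnegative integer weights of sum $d$, with all weight-zero components stable, cf. [Cos].

For $1\le j\le d$, a *tail of weight $j$* is a genus-zero subcurve of weight $j$ that contains $x$ and is cut off by one node. Tails are nested, so by stability a curve has at most one tail of each weight. The curves with a tail of weight $j$ form a smooth divisor $D_j=\{\delta_j=0\}$ in $\mathfrak M$. These tails form a Cartier divisor $T_j$ in the universal curve. Near the node, the universal curve is $uv=\delta_j$ and $T_j=\{u=0\}$. Put
$$\mathcal N_j=\mathcal O(x+T_1+\dots+T_j),\qquad \mathcal O\subset\mathcal N_0\subset\dots\subset\mathcal N_d .$$

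On a fiber $C$, let $T$ be the largest tail of weight at most $j$, possibly empty. Let $C'$ be the closure of $C\smallsetminus T$. Then $\mathcal N_j$ has degree zero on every component of $T$, and its section $1$ vanishes on $T$. On $C'$ this section has one simple zero, at the node, or at $x$ if $T$ is empty.

Now start from $\mathfrak M\times\mathbb P^1$. For $j=1,\dots,d$ in turn, blow up the part lying over $D_j$ of the proper transform of the section $\infty$. The resulting stack $\mathfrak W$ is smooth, and it is flat and projective over $\mathfrak M$. Locally on $\mathfrak M$ it has charts
$$\mathfrak U_0=\{b_0\},\qquad \mathfrak U_j=\{(a_j,b_j):a_jb_j=\delta_j\}\quad(1\le j\le d),\qquad \mathfrak U_{d+1}=\{a_{d+1}\},$$
glued by $b_ja_{j+1}=1$.

The $\mathbb C^\times$-action on $\mathbb P^1$ lifts to $\mathfrak W$. We give the $a$-directions weight $z$ and the $b$-directions weight $-z$. The fixed-point loci are
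$$\{b_0=0\}\simeq\mathfrak M,\qquad \{a_j=b_j=0\}\simeq D_j,\qquad \{a_{d+1}=0\}\simeq\mathfrak M .$$

**Definition/Lemma 2.1.1 [twisting sheaf].** *On the universal curve over $\mathfrak W$ there is an equivariant subsheaf $\mathcal N\subset\mathcal N_d$ that equals $\mathcal N_0$ over $\mathfrak U_0$, equals $\mathcal N_{j-1}+b_j\mathcal N_j$ over $\mathfrak U_j$, and equals $\mathcal N_d$ over $\mathfrak U_{d+1}$. It is flat over $\mathfrak W$ and has the invariant section $1$.*

*Over $\{a_j=b_j=0\}$ write $C=C'\cup T_j$, and let $\psi',\psi''$ be the cotangent classes of $C'$ and $T_j$ at the node. There is a class $y=z+(\text{a non-equivariant divisor class})$ such that:*

1. *the normal bundle of this locus has Euler class $(-y-\psi')(y-\psi'')$;*
2. *$\mathcal N$ restricts to $\mathcal O_{C'}\oplus(\mathcal O_{T_j}\otimes\mathcal Y)$ and $1$ restricts to $(1,0)$, where $\mathcal Y$ is a line bundle on the base with $c_1(\mathcal Y)=y$.*

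*Proof.* Over $\mathfrak U_j$ the sheaf is $\mathcal N_j$ where $b_j\ne0$. It is $\mathcal N_{j-1}$ where $a_j\ne0$, because $\delta_j\mathcal N_j\subset\mathcal N_{j-1}$. On $\mathfrak U_i\cap\mathfrak U_j$ with $i<j$, we have $b_i\ne0$, $a_j\ne0$, and $\delta_l\ne0$ for $i<l<j$. So the definitions agree.

Work over $\mathfrak U_j$. Away from $T_j$ we have $\mathcal N=\mathcal N_j$. Near a point of $T_j$ other than the node we have $\mathcal N_{j-1}=\delta_j\mathcal N_j$, so $\mathcal N=b_j\mathcal N_j$. In both places $\mathcal N$ is a line bundle.

At the node, $\mathcal N\simeq(u,b_j)\subset\mathcal O_{\mathfrak W}[u,v]/(uv-a_jb_j)$. The quotient by this ideal is $(\mathcal O_{\mathfrak W}/b_j)[v]$, which has Tor-dimension one over $\mathfrak W$. Hence $\mathcal N$ is flat. Its generators $e_1=1$ and $e_2=b_j/u$ have the relations
$$b_je_1=ue_2,\qquad ve_1=a_je_2 .$$
When $a_j=b_j=0$, they therefore generate separate line bundles on $C'$ and on $T_j$. The first is trivialized by $1$. The second is $\mathcal N_j|_{T_j}$ tensored with the dual of the $b_j$-direction.

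Define $y$ by requiring the $b_j$-direction to have class $-y-\psi'$. The two normal directions add up to the class $-\psi'-\psi''$ of the normal bundle of $D_j$, which gives (1). The bundle $\mathcal N_j|_{T_j}$ has multidegree zero, so it is pulled back from the base. At the node it is the tangent line of $C'$. Thus $c_1(\mathcal Y)=-\psi'+(y+\psi')=y$, which gives (2). $\square$

### 2.2 The fixed-point components and their contributions.

Fix $0\le k<a\le r$. In this subsection put $L=\mathcal O(d_a)$ and $\lambda=\lambda_a$. We also write $L$ for its first Chern class. Let
$$\mathbf e=\prod_{b>k,\ b\ne a}e_{\lambda_b}\big(R\pi_*f^*\mathcal O(d_b)\big).$$
We use the derived enhancements of the stacks of stable maps, which induce the usual virtual classes [S-T-V]. For $|\beta|=d$, put
$$W=\overline M_{1,1}(Y_k,\beta)\times_{\mathfrak M}\mathfrak W,\qquad K=R\pi_*(f^*L\otimes\mathcal N).$$
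The stack $W$ is proper and quasi-smooth, and $K$ is perfect by flatness.

The line bundle $f^*L\otimes\mathcal N_d$ has nonnegative degree on every component, and positive degree on the minimal genus-one subcurve. So its $H^1$ vanishes, and $K_\infty=\pi_*(f^*L\otimes\mathcal N_d)$ is a vector bundle. In particular
$$R(\lambda)=\sum_{\beta}Q^\beta\int_{[\overline M_{1,1}(Y_k,\beta)]^{\rm vir}}e_\lambda(K_\infty)\,\mathbf e$$
contains no negative power of $\lambda$.

Suppose that $a=k+1$, and let $s$ be the equation of $Y_{k+1}$ in $Y_k$. Then $f^*s\cdot1$ is an invariant section of $K$. Let $Z\subset W$ be its derived zero locus.

**Lemma 2.2.1 [$Z$ quasi-smooth].** *$Z$ is quasi-smooth. Hence it carries an equivariant virtual class.*

*Proof.* At a point of $Z$, the tangent complex relative to $\mathfrak W$ is the fiber of
$$R\Gamma(C,f^*TY_k)\longrightarrow R\Gamma(C,f^*L\otimes\mathcal N).$$
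This arrow is induced by the sheaf map $ds\cdot1$, which is well defined because $f^*s\cdot1=0$. We must show that it is surjective on $H^1$.

The fiber of $\mathcal N$ is either some $\mathcal N_j|_C$ or the direct sum in Lemma 2.1.1. In both cases $C=C'\cup T$, where $1$ vanishes on $T$ and is generically nonzero on each component of $C'$. So $f(C')\subset Y_{k+1}$, and $ds$ is surjective along $C'$.

If $T$ is empty, the cokernel of $ds\cdot1$ is a skyscraper sheaf. Otherwise it is isomorphic to $f^*L|_T$, which has nonnegative degrees on a rational tree. In both cases the cokernel has no $H^1$. Since $H^1$ is right exact on a curve, the claim follows. $\square$

**Proposition 2.2.2 [localization identity].** *Put $\iota(\lambda,z)=\big[(L+\lambda+z)\,J^{(k)}|_{\lambda\to\lambda+z}\big]_+$. Then*
$$R(\lambda)=\sum_\beta Q^\beta\langle\iota(\lambda,-\psi)\rangle^{(k)}_{1,1,\beta}.\tag{2.1}$$
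*If $a=k+1$, then also*
$$R(0)=\sum_\beta Q^\beta\langle\iota(0,-\psi)\rangle^{(k+1)}_{1,1,\beta}.\tag{2.2}$$

*Proof.* The equivariant integral of $e_\lambda(K)\,\mathbf e$ over $[W]^{\rm vir}$ has no negative power of $z$. By virtual localization ([G-P], [C-K-L]), the residues in $z$ of the fixed-point contributions add up to zero. There are three types.

*Type (a): $a_{d+1}=0$.* Here $K=K_\infty$ and the normal weight is $z$. The residues sum to $R(\lambda)$.

*Type (b): $b_0=0$.* Here $K=R\pi_*(f^*L(x))$, which is an extension of $\operatorname{ev}^*L\otimes T_xC$ by $R\pi_*f^*L$. The normal weight is $-z$. The residue is $-\langle L+\lambda-\psi\rangle^{(k)}_{1,1,\beta}$.

*Type (c): $a_j=b_j=0$.* The locus is the union, over $\beta'+\beta''=\beta$ with $|\beta''|=j$, of
$$\overline M_{1,1}(Y_k,\beta')\times_{Y_k}\overline M_{0,2}(Y_k,\beta'').$$
By Lemma 2.1.1,
$$e_\lambda(K)=e_\lambda(R\pi_*f^*L|_{C'})\cdot(L+\lambda+y)\cdot e_{\lambda+y}\big(\pi_*(f^*L|_{T_j}(-\text{node}))\big).$$
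The class $\mathbf e$ splits by the normalization sequence. Since $y-z$ is nilpotent here, the residue in $z$ equals the residue in $y$.

Treat $y$ as a variable, and push forward from the second factor, including $1/(y-\psi'')$. The result is the coefficient $P_{\beta''}(y)$ of $Q^{\beta''}$ in $(L+\lambda+z)J^{(k)}|_{\lambda\to\lambda+z}$, evaluated at $z=y$. So the insertion on the first factor is
$$\operatorname{Res}_y\frac{P_{\beta''}(y)}{-y-\psi'}=-[P_{\beta''}]_+(-\psi').$$
Type (b) supplies the term $\beta''=0$. This proves (2.1).

For (2.2), integrate $\mathbf e$ over $[Z]^{\rm vir}$. Over each fixed-point locus of $W$, the fixed part of $Z$ is the derived zero locus of our section in the weight-zero part of $K$. The moving part of $K$ enters the virtual normal bundle with a minus sign. Also, the derived zero locus of $f^*s$ in $R\pi_*f^*L$ is the derived stack of maps to $Y_{k+1}$. So the three types become the following.

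- In type (a) we have the zero locus of a section of the bundle $K_\infty$. Its class pushes forward to $e(K_\infty)\cap[\overline M_{1,1}(Y_k,\beta)]^{\rm vir}$.
- In type (b) we have $\overline M_{1,1}(Y_{k+1},\beta)$, with its obstruction theory enlarged by the line bundle $\operatorname{ev}^*L\otimes T_xC$. Its class is $(L-\psi)\cap[\overline M_{1,1}(Y_{k+1},\beta)]^{\rm vir}$.
- In type (c) we have $\overline M_{1,1}(Y_{k+1},\beta')\times_{Y_k}\overline M_{0,2}(Y_k,\beta'')$. The moving part of $K$ contributes $e_y(\pi_*f^*L|_{T_j})$.

The tail factors are those found before, at $\lambda=0$. The same residue computation gives (2.2). $\square$

### 2.3 The comparison of genus-one potentials.

Define
$$\mathcal F_k=\langle\hat\tau\rangle^{(k)}_{1,1,0}+\sum_{\beta\ne0}Q^\beta\langle\ \rangle^{(k)}_{1,0,\beta}-\frac{\chi(Y_k)}{24}\log w_0 .$$
This series has no constant term. By a dimension count, its coefficients are homogeneous Laurent polynomials of degree zero in $\lambda_{k+1},\dots,\lambda_r$. Moreover $\mathcal F_r=F_1^X-\frac{\chi(X)}{24}\log w_0$.

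**Theorem 2.3.1 [quantum Lefschetz in genus one].** *The $\mathcal F_k$ do not depend on the $\lambda_a$, and $\mathcal F_0=\mathcal F_1=\dots=\mathcal F_r$.*

*Proof.* Keep the notation of Sec. 2.2. Termwise, the definition of $I$ gives
$$(L+\lambda+z)\,I|_{\lambda\to\lambda+z}=(L+\lambda+z+d_az\partial)\,I .$$
Substitute $I=w_0e^{\hat\tau/z}J^{(k)}$ and use $J^{(k)}=1+O(z^{-2})$. We get
$$\iota=e^{-\tau_a}\big(L+\lambda+d_a\partial\hat\tau+z(1+d_a\partial\log w_0)\big).$$
Apply the string, divisor and dilaton equations, and $\langle\psi\rangle^{(k)}_{1,1,0}=\chi(Y_k)/24$. Then (2.1) becomes
$$e^{\tau_a}R(\lambda_a)\equiv d_a\,\partial\mathcal F_k .$$
So $\mathcal F_k$ contains no negative power of $\lambda_a$. This holds for every $a>k$. By homogeneity, $\mathcal F_k$ is independent of all the $\lambda_a$.

For $a=k+1$, equation (2.2) becomes $e^{\tau_a}R(0)\equiv d_a\,\partial\mathcal F_{k+1}$ in the same way. Hence $\mathcal F_k=\mathcal F_{k+1}$. $\square$

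## 3. The Wronskians of the hypergeometric series.

From now on $\lambda_a=d_a\lambda$, so that
$$\mathbb I=\sum_\beta\tilde q^{\,\beta}\prod_{i=1}^{n|\beta|}(H+\lambda+\alpha_iz)\,M_\beta(z).$$
By Fact 1.1,
$$\nabla\mathbb I=\mathbb IB,\qquad \Omega=GBG^{-1}-z(\partial G)G^{-1},\tag{3.1}$$
where $B$ is polynomial in $(\lambda,z)$ and has degree one. Since $G$ is polynomial of degree zero, it preserves each $V^{\le p}$, and its diagonal blocks $G_p$ depend only on $q$.

### 3.1 The contiguity relation.

Let $A_p$ act on $V^j$ by $\alpha_{p+1-j}$. For $p\ge0$ define $C_p:V^{\le p}\to V^{\le p}$ by
$$C_pv=\prod_{i=1}^{p-j}(z\partial+B+\lambda+\alpha_iz)\,v,\qquad v\in V^j .$$
In particular $C_p$ is the identity on $V^p$.

**Lemma 3.1.1 [contiguity].** *$C_{p+1}(1-U)=C_p(\lambda+zA_p)$ on $V^{\le p}$.*

*Proof.* Let $v\in V^j$ with $j\le p$. Since $\alpha_i+|\beta|=\alpha_{i+n|\beta|}$,
$$\mathbb IC_pv=\sum_\beta\tilde q^{\,\beta}\prod_{i=1}^{p-j+n|\beta|}(H+\lambda+\alpha_iz)\,M_\beta v .$$
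In $\mathbb IC_{p+1}Uv$, the product in front of $M_{\beta'}U_{\beta''}v$ has upper limit $p-j+n|\beta'+\beta''|$. So (1.1) gives $\mathbb IC_{p+1}Uv=\nabla(\mathbb IC_pv)$. By definition, $\mathbb IC_{p+1}v=(\nabla+\lambda+\alpha_{p+1-j}z)\,\mathbb IC_pv$. Subtracting proves the lemma. $\square$

Let $(1-U)_{\le p}$ be the block of $1-U$ on $V^{\le p}$. Denote its inverse by $R_p$ and its superdeterminant by $\Delta_p$. Thus $\Delta_m=\Delta$ and $\Delta_{-1}=1$. The grading of the $U_\beta$ gives $n\,\partial U=U-[\mu,U]$, and the same identity holds for each such block. Therefore
$$n\,\partial\log\Delta_p\equiv-\operatorname{str}R_p .\tag{3.2}$$

**Corollary 3.1.2 [diagonal blocks].** *For $0\le p\le m$:*

1. *$\operatorname{sdet}G_p=w_p\Delta_{p-1}/w_{p-1}$.*
2. *The coefficient $\theta_p$ of $\lambda$ in $\operatorname{str}_p(B+\lambda)$ is $\operatorname{str}R_p-\operatorname{str}R_{p-1}$.*
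3. *Both $\Omega+\lambda$ and $B|_{z=0}+\lambda$ are conjugate to $\lambda(1-U)^{-1}$.*

*Proof.* (1) Set $\lambda=0$ and $z=1$. Then $\Psi_p|_{V^{\le p}}=\operatorname{pr}_{\le p}SGC_p$, and $S-1$ strictly raises the grading. So $w_p$ is a constant multiple of $\operatorname{sdet}C_p\cdot\prod_{j\le p}\operatorname{sdet}G_j$.

Consider the operator on $V^{\le p}$ that equals $1-U$ on $V^{\le p-1}$ and equals $1$ on $V^p$. Its superdeterminant is $\Delta_{p-1}$. By Lemma 3.1.1, following it by $C_p$ gives $C_{p-1}A_{p-1}\oplus1$. Hence $\Delta_{p-1}\operatorname{sdet}C_p$ is a nonzero constant multiple of $\operatorname{sdet}C_{p-1}$. Comparing constant terms gives (1).

(2) Set $\lambda=1$ and $z=0$. Then $B+1=C_{p+1}$ on $V^p$. For $v\in V^{\le p}$ we have $(1-U)R_pv=v-\operatorname{pr}_{p+1}UR_pv$. So Lemma 3.1.1 gives
$$C_{p+1}v=C_pR_pv+\operatorname{pr}_{p+1}UR_pv .$$
Write $(1-U)_{\le p}=\begin{pmatrix}a&b\\c&e\end{pmatrix}$ on $V^{\le p-1}\oplus V^p$, and put $s=e-ca^{-1}b$. The last display, with $p-1$ in place of $p$, shows that $\operatorname{pr}_pC_p=(-ca^{-1},\ 1)$. The last block column of $R_p$ has entries $-a^{-1}bs^{-1}$ and $s^{-1}$. Hence
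$$\theta_p=\operatorname{str}_p(C_pR_p)=\operatorname{str}(s^{-1}+ca^{-2}bs^{-1}).$$
The diagonal blocks of $R_p$ are $a^{-1}+a^{-1}bs^{-1}ca^{-1}$ and $s^{-1}$, while $R_{p-1}=a^{-1}$. This proves (2).

(3) At $z=0$ we have $C_{m+1}=(B+\lambda)C_m$ and $C_{m+1}(1-U)=\lambda C_m$. The operator $C_m$ is invertible once $\lambda$ is inverted, as one sees at $q=0$. This treats $B$, and (3.1) treats $\Omega$. $\square$

### 3.2 Duality.

**Proposition 3.2.1 [duality of Wronskians].** *For $0\le p\le m$,*
$$w_p=w_{N-1-p}\;\Delta^{\frac{N-1}2-p}.$$

*Proof.* Put $\bar U=U(1-U)^{-1}$ and $p'=N-1-p$. Regard $V^{\le p}$ as $V/V^{>p}$, so that $H$ acts on it.

*(a) A differential equation.* Let $\Psi^+$ be given by (1.2) with the upper limit of the product raised by one. As in Lemma 3.1.1,
$$\Psi^+U=(\partial+H)\Psi_p,\qquad \Psi^+=(\partial+H)\Psi_p+\Psi_pA_p .$$
These identities hold on all of $V$. Indeed, the terms with $p-j+n|\beta|<0$ are killed by $\operatorname{pr}_{\le p}$, because $M_\beta V^j\subset V^{\ge j-n|\beta|}$. Hence
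$$(\partial+H)\Psi_p=\Psi_pA_p\bar U .\tag{3.3}$$

*(b) Complementary minors.* Write $V=V_-\oplus V_0\oplus V_+$, where
$$V_-=V^{\le p},\qquad V_0=\bigoplus_{p<j\le p+r}V^j=\ker A_p,\qquad V_+=V^{>p+r}.$$
Then $V_+$ is Poincaré dual to $V^{\le p'}$. For Poincaré adjoints we have $\bar U^\dagger=\bar U$ and $A_{p'}^\dagger=-A_p$.

Put $\Phi=\Psi_pA_p:V\to V_-$, $\ \Xi=\Psi_{p'}^\dagger:V_+\to V$, and $E=\bar UA_p$. If $p'<0$, then $V_+=0$. By (3.3),
$$\partial\Phi+H\Phi=\Phi E,\qquad \partial\Xi+\Xi H=-E\,\Xi .$$
So $P=\Phi\Xi$ satisfies $\partial P+HP+PH=0$. At $q=0$, the map $\Xi$ has image in $V_+$ and $\Phi$ kills $V_+$, so $P$ has no constant term. Since $H$ is nilpotent, it follows that $P=0$.

In blocks, $\Phi=(\Phi_-,0,\Phi_+)$. Thus $P=0$ says $\Phi_-^{-1}\Phi_+=-\Xi_-\Xi_+^{-1}$; call this operator $\Lambda$. Since $E$ kills $V_0$,
$$\partial\log\operatorname{sdet}\Phi_-=\operatorname{str}E_{--}+\operatorname{str}(\Lambda E_{+-}),$$
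$$\partial\log\operatorname{sdet}\Xi_+=-\operatorname{str}E_{++}+\operatorname{str}(E_{+-}\Lambda).$$
These two superdeterminants are constant multiples of $w_p$ and $w_{p'}$. Therefore
$$\partial\log(w_p/w_{p'})=\operatorname{str}(\bar UA_p).$$

*(c) The trace.* The sequence $\alpha_i-\frac1n\big(i+\frac{r-1}2\big)$ has period $n$. It is odd under $i\mapsto1-r-i$, so its mean is zero. Thus
$$A_p=\tfrac1n\big(p-\tfrac{N-1}2-\mu\big)+\Pi,$$
where $\Pi$ acts on $V^j$ by an $n$-periodic function of $j$ with mean zero.

The operator $U$ raises the grading modulo $n$ by one. By cyclicity of the trace, each $U^k$ with $k\ge1$ has the same supertrace on all $n$ residue classes. Hence $\operatorname{str}(\bar U\Pi)=0$. Also $\operatorname{str}(\bar U\mu)=0$, since $\mu^\dagger=-\mu$. Finally, $\operatorname{str}\bar U=-n\,\partial\log\Delta$ by (3.2). So
$$\operatorname{str}(\bar UA_p)=\big(\tfrac{N-1}2-p\big)\,\partial\log\Delta,$$
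and the proposition follows. $\square$

## 4. An exact computation of $F_1^X$ from the Virasoro constraints.

Assume now that $Y$ satisfies the Virasoro constraints. All expressions below are expanded in $\lambda^{-1}$. Each coefficient of $q^\beta\lambda^{-i}$ is then a Laurent polynomial in $z$.

### 4.1 The Virasoro operators as a shift operator.

Put
$$\varepsilon=\frac z{n\lambda},\qquad z'=\frac z{1+\varepsilon},\qquad \lambda'=\lambda+\frac zn,\qquad (\sigma f)(z)=(1+\varepsilon)^{-\mu}f(z').$$
Any operator $P(\lambda,z)$ of degree zero satisfies
$$\sigma\circ P(\lambda,z)=P(\lambda',z)\circ\sigma .\tag{4.1}$$

Conjugation by $z^\mu$ turns $z\ell_0$ into $z^2\partial_z+z(\frac12-nH)$. For a constant matrix $c$,
$$e^{t(z^2\partial_z+cz)}f=(1-tz)^{-c}f\big(z/(1-tz)\big).$$
Taking $t=-1/(n\lambda)$, we obtain
$$\ell:=\sum_{k\ge-1}\frac{t^{k+1}}{(k+1)!}\,\ell_k=z^{-1}(1+\varepsilon)^{nH/z-1/2}\,\sigma .$$

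Define $\mathcal L=\lambda\,\Gamma^{-1}\ell\,\Gamma$, with $\Gamma=\Gamma(H,\lambda,z)$. Put also
$$\eta(\varepsilon)=(1+\varepsilon^{-1})\log(1+\varepsilon)-1=\frac\varepsilon2-\frac{\varepsilon^2}6+\cdots,\qquad g=e^{-\eta(\varepsilon)}(1+\varepsilon)^{-(r+1)/2}.$$

**Lemma 4.1.1 [shift operator].** *We have $\mathcal L=z^{-1}g\,\gamma(H+\lambda)\,\sigma$, where $\gamma(u)\in u\,\mathbb Q[[z/u]]$ has the expansion*
$$\gamma(u)=u+\frac{r+1}{2n}\,z+\frac{c\,z^2}{n^2u}+O(z^3)$$
*with a constant $c$ that vanishes if $n=1$. Moreover*
$$\gamma(H+\lambda)\,\mathbb I(\lambda',z)=\gamma(\nabla+\lambda)\,\mathbb I(\lambda,z).\tag{4.2}$$

*Proof.* Let $x$ be an indeterminate and $u=x+\lambda$. Substitution in Fact 1.2 gives
$$\lambda\,(1+\varepsilon)^{nx/z-1/2}\,\frac{\Gamma(x,\lambda',z)}{\Gamma(x,\lambda,z)}=g\,\gamma(u),\tag{4.3}$$
where
$$\gamma(u)=u\Big(1+\frac z{nu}\Big)^{r/2}\exp\Big(\eta\big(\tfrac z{nu}\big)+\Upsilon\big(\tfrac z{u+z/n}\big)-\Upsilon\big(\tfrac zu\big)\Big).$$
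Together with (4.1), this gives the formula for $\mathcal L$. Expanding $\gamma$ gives the stated form, with $c=\frac{r^2}8-\frac1{24}-\sum_a\frac n{12d_a}$. This vanishes for $n=r=1$.

Now replace $x$ by $x+|\beta|z$ in (4.3) and use (1.3). We get
$$\gamma(u+|\beta|z)\prod_{i=1}^{n|\beta|}(x+\lambda+\alpha_iz)=\gamma(u)\prod_{i=1}^{n|\beta|}(x+\lambda'+\alpha_iz).$$
At $x=H$, this gives the coefficient of $\tilde q^{\,\beta}$ in (4.2). $\square$

### 4.2 The genus-one constraint.

Put $f=zS1=zI/w_0$ and
$$\mathbb S=S(\lambda,z)^{-1}\,\gamma(H+\lambda)\,S(\lambda',z).$$

**Lemma 4.2.1 [genus-one constraint].** *We have $\mathcal T_1+\mathcal T_2\equiv0$, where*
$$\mathcal T_1=\langle\!\langle[\mathcal Lf]_+\rangle\!\rangle_1,\qquad \mathcal T_2=\frac{n\lambda}2\operatorname{Res}_{z}\ z^{-3}g\,\operatorname{str}\big(\mathbb S\,(1+\varepsilon)^{1-\mu}\big).$$

*Proof.* Quantization respects commutators up to a scalar cocycle. At each order in $\lambda^{-1}$, conjugation by $\Gamma$ involves finitely many commutators. Neither $\Gamma$ nor $\ell$ involves $q$. So by the Virasoro constraints and Fact 1.2, the quantization of $\mathcal L$ multiplies the twisted descendant potential by a scalar independent of $q$.

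Divide this identity by the potential, take its genus-one part, and evaluate at $\hat\tau$. The terms containing first derivatives of the genus-one potential combine into its derivative in the direction $[\mathcal Lf]_+$. The remaining term is the contraction of the second-order part of the operator with the Hessian of the genus-zero potential. Thus
$$\mathcal T_1+\tfrac12\operatorname{str}(\mathcal L\circ\mathsf h)\equiv0 .$$
Here $\mathsf h:V[z]\to z^{-1}V[z^{-1}]$ is that Hessian, extended by zero on negative powers of $z$.

The graph of $\mathsf h$ is the tangent space $SV[z]$. Hence
$$(\mathsf hv)(z)=S[S^{-1}v]_+-[v]_+=\operatorname{Res}_w\frac{S(z)S(w)^{-1}-1}{w-z}\,v(w).$$
At each order in $q$ the kernel is a Laurent polynomial, so $\mathsf h$ has finite rank there.

Write $(\mathcal Lv)(z)=a(z)v(z')$, where $a=z^{-1}g\,\gamma(H+\lambda)(1+\varepsilon)^{-\mu}$. Then
$$\operatorname{str}(\mathcal L\circ\mathsf h)=\operatorname{Res}_z\frac{\operatorname{str}\big(S(z)^{-1}a(z)S(z')\big)-\operatorname{str}a(z)}{z-z'} .$$
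The term $\operatorname{str}a(z)$ is independent of $q$. By (4.1),
$$S(z)^{-1}a(z)S(z')=z^{-1}g\,\mathbb S\,(1+\varepsilon)^{-\mu}.$$
Finally $(z-z')^{-1}=n\lambda(1+\varepsilon)z^{-2}$. This proves the lemma. $\square$

**Lemma 4.2.2 [the insertion term].** $\ \mathcal T_1\equiv\partial\big(\mathcal F_0+\frac{N-4}{48}\log\Delta\big)$.

*Proof.* By (4.1) and (4.2),
$$\mathcal Lf=g\,(1+\varepsilon)^{m/2-1}\,w_0^{-1}\,\gamma(\nabla+\lambda)I .$$
We have $g\,(1+\varepsilon)^{m/2-1}=1+\frac{N-4}2\varepsilon+O(\varepsilon^2)$. Since $I=w_0S1$ and $\nabla S=S\Omega$, it follows that $\mathcal Lf=S(u_0+u_1z+\cdots)$, where
$$u_0=\lambda+H+\partial\hat\tau,\qquad u_1=\partial\log w_0+\frac{r+1}{2n}+\frac{N-4}{2n\lambda}\,u_0 .$$
By the string and divisor equations,
$$\langle\!\langle u_0\rangle\!\rangle_1\equiv\partial\Big(\mathcal F_0+\frac{\chi(Y)}{24}\log w_0\Big).$$
Also $\operatorname{str}1=\chi(Y)$. By Corollary 3.1.2 (3) and (3.2),
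$$\operatorname{str}(u_0*)=\operatorname{str}(\Omega+\lambda)\equiv-n\lambda\,\partial\log\Delta .$$
The lemma now follows from Fact 1.3. $\square$

Put
$$\nu_p=\frac N2-p,\qquad \omega_p=\frac{\nu_p(\nu_p-1)}2-\frac1{12}.$$
These satisfy
$$\omega_p-\omega_{p+1}=\nu_{p+1}.\tag{4.4}$$

**Lemma 4.2.3 [the trace term].**
$$\mathcal T_2\equiv\frac12\,\partial\Big(\sum_{p=0}^{m-1}\log w_p+\nu_m\log w_m-\omega_m\log\Delta\Big).$$

*Proof.* By $\mathbb I=SG$, (3.1) and (4.2), the operator $\mathbb S$ is regular at $z=0$, and
$$\mathbb S=G(\lambda,z)\Big(B+\lambda+\frac{r+1}{2n}z+\frac{cz^2}{n^2}\big(B|_{z=0}+\lambda\big)^{-1}\Big)G(\lambda',z)^{-1}+O(z^3).$$

By Corollary 3.1.2 (3), the term containing $c$ contributes $\frac c{2n}\operatorname{str}(1-U)$ to $\mathcal T_2$. This is independent of $q$: if $n=1$ then $c=0$, and if $n\ge2$ then $U$ has no diagonal blocks. So we may replace $\mathbb S$ by
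$$\mathbb S'=G(\lambda,z)\Big(B+\lambda+\frac{r+1}{2n}z\Big)G(\lambda',z)^{-1}.$$

This operator is polynomial of degree one, so $\operatorname{str}_p\mathbb S'=P_p\lambda+P'_pz$ for scalar series $P_p,P'_p$. On $V^p$,
$$g\,(1+\varepsilon)^{1-\mu}=e^{-\eta(\varepsilon)}(1+\varepsilon)^{\nu_p+1/2}=1+\nu_p\varepsilon+\omega_p\varepsilon^2+O(\varepsilon^3).$$
Hence
$$\mathcal T_2\equiv\frac12\sum_{p=0}^m\Big(\frac{\omega_p}nP_p+\nu_pP'_p\Big).\tag{4.5}$$

Expand $G$ and $B$ according to how they shift the grading:
$$G=\Big(\bigoplus_pG_p\Big)(1+\lambda G'+zG''+\cdots),\qquad B=B^++\lambda B'+zB''+\cdots .$$
Here $B^+$ raises the grading by one, $B'$ and $B''$ preserve it, and $G'$ and $G''$ lower it by one. The omitted terms lower it further. Up to conjugation by $\bigoplus G_p$, the block-diagonal part of $\mathbb S'$ is
$$\lambda\big(1+B'+[G',B^+]\big)+z\Big(\frac{r+1}{2n}+B''+[G'',B^+]-\frac1nB^+G'\Big).$$

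Since $\Omega$ is independent of $z$, equation (3.1) gives
$$\operatorname{str}_p\big(B''+[G'',B^+]\big)=\partial\log\operatorname{sdet}G_p .$$
Put $x_p=\operatorname{str}_p(G'B^+)=\operatorname{str}_{p+1}(B^+G')$, so that $x_{-1}=x_m=0$. Then
$$P_p=\theta_p+x_p-x_{p-1},\qquad P'_p\equiv\partial\log\operatorname{sdet}G_p-\frac{x_{p-1}}n .$$

By (4.4), all the $x_p$ cancel in (4.5). Corollary 3.1.2 and (3.2) then give
$$\mathcal T_2\equiv\frac12\,\partial\sum_{p=0}^m\Big(-\omega_p\log\frac{\Delta_p}{\Delta_{p-1}}+\nu_p\log\frac{w_p\Delta_{p-1}}{w_{p-1}}\Big).$$
By (4.4) again, all the $\Delta_p$ with $p<m$ cancel. Since $\nu_p-\nu_{p+1}=1$, what remains is the stated expression. $\square$

### 4.3 An exact expression of $F_1^X$.

**Theorem 4.3.1 [genus-one mirror formula].** *Let $X\subset Y$ be as in Sec. 1. Assume that $Y$ satisfies the Virasoro constraints, as it does if its quantum cohomology is generically semisimple. Then*
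$$F_1^X=\frac{\chi(X)}{24}\log w_0-\frac12\sum_{p=0}^{N-1}\log w_p-\frac{(N+1)(3N-2)}{48}\log\Delta .$$
*Equivalently, formula (0.1) holds.*

*Proof.* Combine Lemmas 4.2.1–4.2.3. None of the series under $\partial$ has a constant term, so
$$\mathcal F_0=-\frac12\sum_{p=0}^{m-1}\log w_p-\frac{\nu_m}2\log w_m+\Big(\frac{\nu_m(\nu_m-1)}4-\frac{N-2}{48}\Big)\log\Delta .$$

For $p\ge N$, Proposition 3.2.1 gives $w_p=\Delta^{\nu_p-1/2}$. Moreover
$$\sum_{p=N}^{m-1}\big(\nu_p-\tfrac12\big)=\frac12\Big(\frac{N^2}4-\nu_m^2\Big).$$
After substitution, all terms involving $\nu_m$ cancel, and
$$\mathcal F_0=-\frac12\sum_{p=0}^{N-1}\log w_p-\Big(\frac{N^2}{16}+\frac{N-2}{48}\Big)\log\Delta .$$
By Theorem 2.3.1, $\mathcal F_0=F_1^X-\frac{\chi(X)}{24}\log w_0$. This proves the first formula.

Finally, apply Proposition 3.2.1 to the terms with $\frac{N-1}2<p\le N-1$. The sum of $p-\frac{N-1}2$ over these $p$ is $N^2/8$ for even $N$, and $(N^2-1)/8$ for odd $N$. This gives (0.1). $\square$

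## 5. Remarks on the BCOV conjecture.

**Threefolds and fourfolds.**

Suppose that $V^1=H^2(Y)$, as is the case for every $G/P$. Let $\rho=b_2(Y)$, and let
$$\mathcal J=\det\big(\partial\log Q_i/\partial\log q_j\big)$$
be the Jacobian of the mirror map.

For $D\in H^2(Y)$ put $\partial_Dq^\beta=(D\cdot\beta)q^\beta$. The divisor equation gives $\mathbb ID=(z\partial_D+D)I$. So $w_1$ is the determinant of the vectors $I$ and $(\partial_D+D)I$ modulo $V^{>1}$, at $\lambda=0$ and $z=1$, as $D$ runs through a basis. There $I=w_0(1+\tau)$, and hence $w_1=w_0^{1+\rho}\mathcal J$. Substituting in (0.1) gives the following.

**Corollary 5.1 [BCOV and Klemm–Pandharipande formulas].** *In the situation of Theorem 4.3.1, suppose that $V^1=H^2(Y)$. Then*
$$F_1^X=\tfrac12\log\Big(w_0^{\,\chi(X)/12-3-\rho}\,\mathcal J^{-1}\,\Delta^{-1/6}\Big)\qquad\text{if }N=3,$$
$$F_1^X=\log\Big(w_0^{\,\chi(X)/24-2-\rho}\,\mathcal J^{-1}\,\Delta^{-1/24}\Big)\qquad\text{if }N=4 .$$

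These are the expressions of [BCOV] and [K-P], with the holomorphic ambiguity determined. The classical term linear in $\log q$ has been removed from both sides.

**Grassmannian manifolds.**

For $Y=Gr(k,n)$, the eigenvalues of $U$ are $\tilde q^{1/n}(\zeta_1+\dots+\zeta_k)$. Here $\{\zeta_1,\dots,\zeta_k\}$ runs over the $k$-element sets of roots of $\zeta^n=(-1)^{k-1}$, cf. [S-T]. The series $w_0$ and $\tau$ are given in closed form by [B-CF-K]. For the five threefolds of [Ha-K] one finds:

| $Y$ | $(d_1,\dots,d_r)$ | $\Delta$ |
|---|---|---|
| $Gr(2,5)$ | $(1,1,3)$ | $1-297q-729q^2$ |
| $Gr(2,5)$ | $(1,2,2)$ | $1-176q-256q^2$ |
| $Gr(2,6)$ | $(1^4,2)$ | $(1-108q)(1+4q)$ |
| $Gr(3,6)$ | $(1^6)$ | $(1-64q)(1-q)^2$ |
| $Gr(2,7)$ | $(1^7)$ | $1-57q-289q^2+q^3$ |

For the first row, Corollary 5.1 is formula (4.9) of [Ha-K]. For the last row, it is the formula of [Ho-K: Sec. (2-4.c)] for the Grassmannian threefold.

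As a check, in the last case $\chi=-98$, $c_2\cdot H=84$, $w_0=1+5q+\cdots$ and $\tau=(14q+\cdots)H$. The degree-one invariant is then
$$49-\frac{365}{12}-7+\frac{57}{12}=\frac{196}{12},$$
which is the expected contribution of the $196$ lines.

**Other ambient manifolds.**

For a hypersurface in $\mathbb P^{n-1}$ we have $\Delta=1-n^nq$. The exponent $\kappa_N$ is $(n-1)/48$ for odd $n$ and $(n-4)/48$ for even $n$, as in [Zi].

A Calabi–Yau complete intersection of arbitrary ample divisors is anticanonical in the intersection of all but one of them. That intersection is a Fano manifold when it is smooth, and Theorem 4.3.1 applies to it with $n=r=1$ whenever it satisfies the Virasoro constraints.

Theorem 4.3.1 concerns the Gromov–Witten side of the BCOV conjecture. Identifying its right-hand side with the analytic torsion of a mirror family is a separate problem, which we do not address. For hypersurfaces in projective space this is done in [E-F-M].
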